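\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\SSS}{{\sf S}}
\newcommand{\AAA}{{\sf A}}
\newcommand{\CCC}{{\sf C}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mull}{{\tt M}}
\newcommand{\sgn}{{\tt sgn}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Bounds for Brauer characters]{Bounds for Brauer characters of symmetric and alternating groups}
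\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the irreducible Brauer character ratios of the symmetric and alternating groups in terms of the first row of the labeling partition and the number of fixed points. The bound is uniform in the characteristic and, in terms of these parameters, optimal up to a constant in the exponent. In particular, Roichman's theorem on complex characters holds in every characteristic. We also treat the double covers, and prove the Larsen--Shalev bound for Brauer characters of degree at most $\exp(n^{o(1)})$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and an algebraically closed field $\F$ of that characteristic. Our subject is

\vspace{2mm}\noindent
{\bf Problem 1.} {\em Let $H$ be $\SSS_n$, $\AAA_n$ or one of their double covers. Bound the ratio $|\varphi(g)|/\varphi(1)$, uniformly in $n$ and $p$, for all irreducible $p$-Brauer characters $\varphi$ of $H$ and all $p$-regular $g\in H$.}
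\vspace{2mm}

Write $\fix(g)$ and $\supp(g)$ for the numbers of points fixed and moved by $g\in\SSS_n$. For complex characters the basic result is Roichman's theorem \cite{Ro} of 1996: there are constants $b>0$ and $q<1$ such that, for $n\geq5$,
\begin{equation}\label{ERo}
\frac{|\chi^\la(g)|}{\chi^\la(1)}\leq\max\Bigl(\frac{\la_1}n,\frac{\la_1'}n,q\Bigr)^{b\supp(g)}.
\end{equation}
Following \cite{FL,MS}, Larsen and Shalev \cite{LS} proved that $|\chi(g)|\leq\chi(1)^{E(g)+o(1)}$. Here $E(g):=\sum_k e_k/k$, where $n^{e_1+\dots+e_k}$ is the number of points in cycles of $g$ of length at most $k$, or $1$ if there are none. For later refinements see \cite{FS,LM,TT,Te}.

These results rest on explicit character formulas or on harmonic analysis, and neither is available in characteristic $p$. Even the degrees $\varphi(1)$ are unknown. Brauer character ratios of $GL_n(q)$ and $SL_n(q)$ in cross characteristic were bounded, for a large class of elements, in \cite{BLST}. For symmetric groups, the only general estimates we know come from generation by conjugates of $g$, as in \cite{GS}, and these do not improve as the character grows. In particular, it appears to have been open whether \eqref{ERo} has a modular analogue. We show that it does.

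For a $p$-regular partition $\la$ of $n$, let $\varphi^\la$ be the Brauer character of the irreducible $\F\SSS_n$-module $D^\la$, and define $\la^\Mull$ by $D^{\la^\Mull}\cong D^\la\otimes\sgn$. The {\em level} of $\la$, or of $D^\la$, is
$$\ell:=n-\max(\la_1,\la_1^\Mull).$$
It vanishes exactly when $\dim D^\la=1$. We always assume that $n\geq5$. A constant is called {\em absolute} if it depends on none of $p$, $n$, $\la$, $g$.

\vspace{2mm}\noindent
{\bf Theorem A.} {\em There is an absolute constant $c>0$ such that, for every $p$-regular partition $\la$ of $n$ of level $\ell\geq1$ and every $p$-regular $g\in\SSS_n$,
$$\frac{|\varphi^\la(g)|}{\varphi^\la(1)}\leq\Bigl(\frac{\fix(g)+\ell}{n+\ell}\Bigr)^{c\ell}\leq\max\Bigl(\frac{\la_1}n,\frac{\la_1^\Mull}n,\frac12\Bigr)^{c\supp(g)/4}.$$}

Apart from the value of $c$, the first bound is the best possible in terms of $n$, $\ell$ and $\fix(g)$; see Remark~\ref{RSharp}.

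\vspace{2mm}\noindent
{\bf Theorem A$'$.} {\em There is an absolute constant $c>0$ with the following properties.
\begin{enumerate}
\item[(i)] The bounds of Theorem A hold for every irreducible constituent of the restriction of $\varphi^\la$ to $\AAA_n$ and every $p$-regular $g\in\AAA_n$.
\item[(ii)] Let $p>2$, and let $\psi$ be a faithful irreducible Brauer character of a Schur double cover of $\SSS_n$ or $\AAA_n$. Then $|\psi(\hat g)|\leq e^{-c\supp(g)}\psi(1)$ for every $p$-regular element $\hat g$ with image $g\in\SSS_n$.
\end{enumerate}}
\vspace{2mm}

For small level we can take the whole cycle type into account. Let $m_k(g)$ be the number of $k$-cycles of $g$.

\vspace{2mm}\noindent
{\bf Theorem B.} {\em There is an absolute constant $C$ such that, for $\la$ and $g$ as in Theorem A and $\tau:=\max_{k\geq2}(m_k(g)/\ell)^{1/k}$,
$$\frac{|\varphi^\la(g)|}{\varphi^\la(1)}\leq\Bigl(C\cdot\frac{\fix(g)+(1+\tau)\,\ell\log(2n/\ell)}{n}\Bigr)^{\ell}.$$}

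We record two consequences. The second bounds the mixing time of the modular tensor product Markov chains of \cite{BDLT} for symmetric groups.

\vspace{2mm}\noindent
{\bf Corollary C.} {\em For each $\eps>0$ there is $n_0$, independent of $p$, such that
$$|\varphi^\la(g)|\leq\varphi^\la(1)^{E(g)+2\eps}$$
whenever $n\geq n_0$, $\varphi^\la(1)\leq\exp(n^\eps)$ and $g\in\SSS_n$ is $p$-regular.}

\vspace{2mm}\noindent
{\bf Corollary D.} {\em There is an absolute constant $C$ with the following property. Let $\la$ have level $\ell\geq1$, and let $k\geq C(n\log n)/\ell$. Then for every irreducible $\F\SSS_n$-module $D$, with projective cover $P(D)$,
$$[(D^\la)^{\otimes k}:D]=(1+\vartheta)\,\frac{(\dim D^\la)^k\dim P(D)}{n!}\qquad\text{with }|\vartheta|\leq1/n.$$}

\begin{Remark}
We do not prove the Larsen--Shalev bound for all Brauer characters. When $\varphi(1)$ is superexponential in $n$, our bounds are weaker than those known for complex characters. Our constant $c$ is effective but very small.
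\end{Remark}

The plan of the proof is taken from the work of Kleshchev, Morotti and Tiep \cite{KMT} on irreducible restrictions. They link the level to vectors fixed by a large natural subgroup, and play the upper bound given by an induced module against a lower bound for $\dim D^\la$ in terms of $\ell$. A crude bound on $\ell$ comes first, and the comparison then sharpens it. We use the same two stages, with an elementary abelian subgroup generated by disjoint cycles in place of their doubly transitive subgroup.

After the preliminary Section~\ref{SPrel}, we prove in Section~\ref{SWeights} that a typical weight of this subgroup on $D^\la$ is non-trivial on at least $c\ell$ of the cycles. If this failed, a large alternating subgroup would fix a vector, so $\ell/n$ would be small, and the dimension comparison would give a contradiction. The new ingredient needed for the first stage is a concentration inequality for irreducible modules in any characteristic, Proposition~\ref{PConc}.

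Section~\ref{SHooks} reduces arbitrary permutations to these weights. We bound the value of a Brauer character on a long cycle by counting composition factors in its product with the exterior algebra of the permutation module. This count can only grow on restriction to Young subgroups, so it can be estimated in $\SSS_6$, in the spirit of the branching recognition results of \cite[\S2.3]{KMT}. Section~\ref{SWreath} treats small level by means of invariants in wreath products, and Section~\ref{SMain} completes the proofs.

\section{Preliminary results}\label{SPrel}

\subsection{Generalities}
We write $S^\mu$ and $M^\mu$ for the Specht and permutation modules, and use \cite{Ja} for their basic properties. Their composition factors $D^\nu$ satisfy $\nu\unrhd\mu$, and
\begin{equation}\label{ELevel}
D^\nu\text{ is a composition factor of }M^{(n-j,1^j)}\text{ if and only if }\nu_1\geq n-j.
\end{equation}
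In particular, a module of level $\ell$ has dimension at most $n^\ell$.

For bounded $n$ there are only finitely many irreducible Brauer characters of the groups in Problem~1, taking all $p$ together, since for $p>n$ they are the complex characters. A faithful one satisfies $|\varphi(g)|<\varphi(1)$ for non-central $g$. So in Theorems A and A$'$ we may assume that $n$ exceeds any given absolute constant.

\subsection{Families of cycles}
Put $r:=3$ if $p\neq3$ and $r:=5$ if $p=3$, and let $N:=\lfloor n/r\rfloor$. A {\em family} is a set of $r$-cycles with pairwise disjoint supports. Every family lies in a {\em full} family, that is, one of size $N$. We reserve the letter $\cA$ for a full family.

Let $\cP$ be a family, and let $X$ be a module for a group containing $\cP$. Since $p\neq r$, we have $X=\bigoplus_{J\subseteq\cP}X_J$, where the {\em weight space} $X_J$ is spanned by the common eigenvectors of $\cP$ whose eigenvalue differs from $1$ exactly at the members of $J$. For $0<z\leq1$ put
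$$Z_\cP(X,z):=\sum_{J\subseteq\cP}z^{|J|}\dim X_J.$$
This is additive on short exact sequences and multiplicative on outer tensor products. It is unchanged by tensoring with $\sgn$.

The element $\prod_{t\in J}(1-t)$ is invertible on $X_J$. It annihilates $M^{(n-j,1^j)}$ if $|J|>j$, because each $j$-tuple of points is fixed by some $t\in J$. Hence, by \eqref{ELevel},
\begin{equation}\label{EVanish}
(D^\nu)_J=0\quad\text{if $|J|$ exceeds the level of $\nu$.}
\end{equation}

Given a non-zero module $X$ and a family, we regard $J$ as a random subset of the family, taking each value with probability $\dim X_J/\dim X$. We write $\Pb$ and $\Ex$ for probability and expectation. The random subset attached to a subfamily $\cP$ is distributed as $J\cap\cP$.

\begin{Lemma}\label{LSample}
Let $X$ be an $\F\SSS_n$-module, let $\cP\subseteq\cQ$ be families, and let $J\subseteq\cQ$ be random. Put $a:=(1-z)|\cP|/|\cQ|$. Then the expectation of $z^{|J\cap\cP|}$, conditional on $|J|=j$, is at most $e^{-aj}$.
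\end{Lemma}

\begin{proof}
Every permutation of $\cQ$ is induced by conjugation in $\SSS_n$, so all $j$-subsets are equally likely. The expectation is therefore the $j$th elementary symmetric mean of $|\cP|$ copies of $z$ and $|\cQ|-|\cP|$ copies of $1$. By Maclaurin's inequality it is at most $(1-a)^j$.
\end{proof}

\subsection{A dimension bound}\label{SSInd}
Let $\la=(n-\ell,\mu)$ be $p$-regular, with $1\leq\ell\leq N$. Put
$$d:=\dim D^\mu,\qquad M:=\ind_{\SSS_{n-\ell}\times\SSS_\ell}^{\SSS_n}(\F\boxtimes D^\mu).$$
Thus $M=\bigoplus_SM(S)$, where $S$ runs over the $\ell$-subsets of $\{1,\dots,n\}$. Each $M(S)$ has dimension $d$, and the pointwise stabilizer of $S$ acts trivially on it. The following is a variant of the lower bound \cite[Theorem A]{KMT2} in which the unknown factor $d$ is retained.

\begin{Lemma}\label{LInd}
$D^\la$ is a composition factor of $M$, and $\dim D^\la\geq\binom N\ell(r-1)^\ell d$.
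\end{Lemma}

\begin{proof}
Work in the Grothendieck group modulo the span of the $D^\nu$ with $\nu_1>n-\ell$. For $\alpha\vdash\ell$, Young's rule gives $\ind(\F\boxtimes S^\alpha)\equiv S^{(n-\ell,\alpha)}$. James's row removal theorem \cite{Ja3} states that $[S^{(n-\ell,\alpha)}:D^{(n-\ell,\beta)}]=[S^\alpha:D^\beta]$. So the additive maps $X\mapsto\ind(\F\boxtimes X)$ and $D^\beta\mapsto D^{(n-\ell,\beta)}$ agree on Specht modules, and hence everywhere. Thus $M\equiv D^\la$.

Let $J\subseteq\cA$ have size $\ell$. By \eqref{EVanish}, $\dim(D^\la)_J=\dim M_J$. The sets $S$ containing one point from each cycle in $J$ form a regular $\langle J\rangle$-orbit, and $\cA\setminus J$ acts trivially on the corresponding $M(S)$. Hence $\dim M_J\geq(r-1)^\ell d$. Now sum over $J$.
\end{proof}

\section{Weights and levels}\label{SWeights}

The goal of this section is:

\begin{Theorem}\label{TWeights}
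There is an absolute constant $c_1>0$ such that, for $D^\la$ of level $\ell$ and random $J\subseteq\cA$, we have $\Ex\,e^{-|J|}\leq e^{-c_1\ell}$.
\end{Theorem}

Throughout the section, $V:=D^\la$ has level $\ell\geq1$.

\subsection{Modules of small level}

\begin{Proposition}\label{PSmall}
If $\ell\leq N/1000$, then $\Ex\,e^{-|J|}\leq0.9^\ell$.
\end{Proposition}

\begin{proof}
Tensoring with $\sgn$, we may assume that $\la_1=n-\ell$, and use the notation of \S\ref{SSInd}. Put $\gamma:=1+(r-1)/e$, so that $1\leq\gamma\leq0.87(r-1)$. For an $\ell$-set $S$, let $u(S)$ be the number of members of $\cA$ whose support meets $S$ in exactly one point. The sum of the $M(S')$ over the $\langle\cA\rangle$-orbit of $S$ is free over the group generated by these $u(S)$ cycles. Therefore
$$Z_\cA(V,e^{-1})\leq Z_\cA(M,e^{-1})\leq d\sum_S(\gamma/r)^{u(S)}.$$
The last sum is the coefficient of $y^\ell$ in
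$$\Bigl(1+\gamma y+\sum_{i\geq2}\binom riy^i\Bigr)^N(1+y)^{n-rN}.$$
This polynomial is dominated coefficientwise by $\exp(ay+10Ny^2)$, where $a:=\gamma N+4$. So the sum is at most
$$\sum_i\frac{a^{\ell-2i}(10N)^i}{(\ell-2i)!\,i!}\leq\frac{a^\ell}{\ell!}\exp(10N\ell^2/a^2)\leq\frac{a^\ell}{\ell!}e^{\ell/100}.$$
By Lemma~\ref{LInd}, $\dim V\geq d(r-1)^\ell(N-\ell)^\ell/\ell!$. Since $N\geq1000$, we get
$$\Ex\,e^{-|J|}\leq\bigl(0.872\,e^{0.01}/0.999\bigr)^\ell\leq0.9^\ell.\qedhere$$
\end{proof}

\subsection{Concentration of weights}
We now show that $|J|$ cannot be both small and large with appreciable probability. This is false for reducible modules. Irreducibility enters through the familiar fact that an invariant submodular function on subspaces has an invariant minimizer. Compare \cite[\S6.1]{ABRS}, and the results on almost invariant subspaces in \cite{KP,PR}. Put $K:=576^2$.

\begin{Proposition}\label{PConc}
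If $N\geq8$ and $x\geq3$, then for random $J\subseteq\cA$,
$$\min\bigl(\Pb(|J|\leq x),\ \Pb(|J|>Kx)\bigr)\leq e^{-x}.$$
\end{Proposition}

\begin{proof}
For subspaces $X,Y$ of $V$ put $\rho(X,Y):=(\dim(X+Y)-\dim Y)/\dim V$. Then
$$\rho(X,Y')\leq\rho(X,Y)+\rho(Y,Y'),\qquad\rho(X,Y\cap Y')\leq\rho(X,Y)+\rho(X,Y').$$
For a family $\cP$, let $U_x(\cP)$ be the sum of the $V_J$ with $J\subseteq\cP$ and $|J|\leq x$.

\smallskip\noindent
{\sf Claim 1:} If $\cP$ and $\cQ$ are families with disjoint supports and $|\cQ|\leq|\cP|$, then $\rho(U_x(\cP),U_{12x}(\cQ))\leq e^{-2x}$.

Both subspaces are sums of weight spaces for $\cP\cup\cQ$. So for random $J\subseteq\cP\cup\cQ$, the left side is at most $\Pb(|J\cap\cP|\leq x,\ |J|>12x)$. Apply Lemma~\ref{LSample} with $z=e^{-1}$, so that $a>1/4$. By Markov's inequality, this probability is at most $e^xe^{-3x}$.

\smallskip\noindent
{\sf Claim 2:} For any two full families $\cA$ and $\cB$, we have $\rho(U_x(\cA),U_{576x}(\cB))\leq8e^{-2x}$.

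Let $k:=\lfloor N/3\rfloor$. Choose $\cP\subseteq\cA$ of size $k$, and split $\cB$ into four families $\cB_i$ of size at most $k$. For each $i$ there is a family $\cQ_i$ of size $k$ whose support avoids those of $\cP$ and $\cB_i$. Claim 1, applied to $(\cP,\cQ_i)$ and then to $(\cQ_i,\cB_i)$, gives $\rho(U_x(\cP),U_{144x}(\cB_i))\leq2e^{-2x}$. The claim follows, since $U_x(\cA)\subseteq U_x(\cP)$ and $\bigcap_iU_{144x}(\cB_i)\subseteq U_{576x}(\cB)$.

\smallskip
Now define, for each subspace $X$ of $V$,
$$\Phi(X):=\frac1{n!}\sum_{g\in\SSS_n}\Bigl(\rho(gU_x(\cA),X)+\rho(X,gU_{Kx}(\cA))\Bigr).$$
By Claim 2, $\Phi(U_{576x}(\cA))\leq16e^{-2x}\leq e^{-x}$. For any subspaces $X,X',Y$ we have
$$\dim(X+X'+Y)+\dim((X\cap X')+Y)\leq\dim(X+Y)+\dim(X'+Y),$$
with equality if $Y=0$. Hence $\Phi(X+X')+\Phi(X\cap X')\leq\Phi(X)+\Phi(X')$. As $\Phi$ takes finitely many values, it has minimizers, and the sum of two minimizers is a minimizer. The largest one is an $\SSS_n$-submodule, because $\Phi(gX)=\Phi(X)$. So it is $0$ or $V$. It remains to note that $\Phi(0)=\Pb(|J|\leq x)$ and $\Phi(V)=\Pb(|J|>Kx)$.
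\end{proof}

\subsection{Vectors fixed by a large alternating subgroup}
The induction in the next proof is modeled on the Lov\'asz local lemma for subspaces \cite{AKS}.

\begin{Proposition}\label{PFixed}
Let $\eps:=10^{-4}$. There is an absolute constant $\delta>0$ with the following property. If $n$ is sufficiently large and $\Pb(|J|\leq\delta n)>e^{-\delta n}$ for random $J\subseteq\cA$, then $\ell\leq\eps n+4$.
\end{Proposition}

\begin{proof}
Take $\delta:=\frac{\eps}{36K}e^{-36K/\eps}$. By Proposition~\ref{PConc},
\begin{equation}\label{ETail}
\Pb(|J|>Kx)\leq e^{-x}\qquad\text{for all }x\geq\delta n.
\end{equation}
Put $n_j:=j(r-1)+1$, let $t_j$ be the $r$-cycle $(n_{j-1},n_{j-1}+1,\dots,n_j)$, and let $H_j:=\langle t_1,\dots,t_j\rangle$, with $H_{-1}=H_0=1$. For $j\geq2$ we have $H_j=\AAA_{n_j}$. Indeed, a transitive group generated by cycles of prime length is primitive, and $[t_1,t_2]$ is a $3$-cycle.

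Let $m$ be maximal with $n_m\leq(1-\eps)n$. Choose a family $\cP$ of size $k:=\lfloor\eps n/5\rfloor\geq\eps n/6$ supported on the points fixed by $H_m$. Put $W_j:=V^{H_j}$ and $w_j:=\dim W_j/\dim V$.

Let $0\leq j<m$. The symmetric group on the fixed points of $H_{j-1}$ acts on $W_{j-1}$, and in this group $t_{j+1}$ is conjugate to every member of $\cP$. So the rank of $1-t_{j+1}$ on $W_{j-1}$ equals $\frac1k\sum_{J\subseteq\cP}|J|\dim(W_{j-1})_J$. Moreover, $W_{j+1}$ is the kernel of $1-t_{j+1}$ on the subspace $W_j$ of $W_{j-1}$. Splitting the sum at $|J|=Kx$ and using \eqref{ETail}, we obtain
\begin{equation}\label{EStep}
w_j-w_{j+1}\leq\frac{Kx}k\,w_{j-1}+e^{-x}\qquad\text{for all }x\geq\delta n.
\end{equation}

We prove by induction on $j\leq m$ that
$$w_j\geq w_{j-1}/2\qquad\text{and}\qquad y_j:=\delta n-\log w_j\leq\delta n(1+6K/k)^j.$$
This is clear for $j=0$. Assume it for some $j<m$. Then $y_j\leq\delta ne^{36K/\eps}$, so $3Ky_j/k\leq1/2$. For large $n$ we also have $e^{-\delta n}\leq\delta\leq Ky_j/k$. Thus \eqref{EStep} with $x=y_j$ gives
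$$1-\frac{w_{j+1}}{w_j}\leq\frac{2Ky_j}k+e^{-\delta n}\leq\frac{3Ky_j}k\leq\frac12.$$
Hence $w_{j+1}\geq w_j/2$ and $y_{j+1}\leq y_j+6Ky_j/k$, completing the induction.

So $\AAA_{n_m}$ fixes a non-zero vector of $V$, and $\SSS_{n_m}$ fixes a non-zero vector of $V$ or $V\otimes\sgn$. By Frobenius reciprocity and \eqref{ELevel}, $\ell\leq n-n_m\leq\eps n+4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TWeights}]
Since $V$ is faithful, $\Ex\,e^{-|J|}\leq1-(1-e^{-1})/n!$. So we may assume that $n$ is large. By Proposition~\ref{PSmall}, we may also assume that $\ell>N/1000>10^{-4}n+4$. Then $\Pb(|J|\leq\delta n)\leq e^{-\delta n}$ by Proposition~\ref{PFixed}, whence $\Ex\,e^{-|J|}\leq2e^{-\delta n}\leq e^{-\delta\ell/2}$.
\end{proof}

\section{Cycles and hooks}\label{SHooks}

\subsection{Values on a single cycle}
Let $\Lambda_m$ be the exterior algebra of the natural permutation module of $\SSS_m$ over $\F$. Its Brauer character is $2\sum_{k=0}^{m-1}\chi_k$, where $\chi_k$ is that of the hook module $S^{(m-k,1^k)}$. Let $\cH_m$ be the set of composition factors of $\Lambda_m$. For an $\F\SSS_m$-module $X$ put
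$$\eta(X):=2^{-m}\sum_{D\in\cH_m}[X\otimes\Lambda_m:D]\dim D.$$
Thus $\eta(X)\leq\dim X$. The next lemma exploits the well-known fact that the values of a Brauer character are the eigenvalues of tensoring with it; see \cite{BDLT}.

\begin{Lemma}\label{LCycle}
Let $m\geq6$ be prime to $p$, and let $g\in\SSS_m$ be an $m$-cycle.
\begin{enumerate}
\item[(i)] If $X$ is an $\F\SSS_m$-module with Brauer character $\xi$, then $|\xi(g)|\leq\eta(X)$.
\item[(ii)] If $m$ is odd and $X$ is an $\F\AAA_m$-module with Brauer character $\xi$, then $|\xi(g)|\leq\sqrt m\,\eta(\ind^{\SSS_m}X)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $w:=\sum_k(-1)^k\chi_k$. Then $w(x)$ is the determinant of $1-x$ on the complex reflection representation. It equals $m$ if $x$ is an $m$-cycle, and $0$ otherwise.

If $k$ and $k'$ have different parities, then $\chi_k$ and $\chi_{k'}$ have no common constituent. For odd $p$, this holds because the $\chi_k$ are irreducible and distinct, by Peel's theorem \cite[24.1]{Ja}. For $p=2$, the integer $m$ is odd and $(m-k,1^k)$ has $(m+(-1)^k)/2$ nodes of residue $0$, so the two characters lie in different blocks. Hence the coefficient in $w$ of an irreducible module $D$ is $\pm\frac12[\Lambda_m:D]$.

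(i) We have $\xi w=\xi(g)w$. Comparing coefficients of $D$ gives
$$|\xi(g)|\,[\Lambda_m:D]\leq[X\otimes\Lambda_m:D].$$
Multiply by $\dim D$ and sum over $D\in\cH_m$.

(ii) Let $g'$ represent the other $\AAA_m$-class of $m$-cycles, and put $\tilde X:=\ind^{\SSS_m}X$. By (i), $|\xi(g)+\xi(g')|\leq\eta(\tilde X)$. By \cite[2.5.13]{JK}, $\chi_{(m-1)/2}$ restricts to $\AAA_m$ as a sum $\chi^++\chi^-$ of two characters. Their difference takes values $a$ and $-a$ at $g$ and $g'$, where $|a|=\sqrt m$, and vanishes on all other classes. So
$$\ind^{\SSS_m}(\xi\chi^+)-\ind^{\SSS_m}(\xi\chi^-)=\frac am\bigl(\xi(g)-\xi(g')\bigr)w.$$
The sum of the two induced characters is $(\ind^{\SSS_m}\xi)\chi_{(m-1)/2}$. Hence the coefficient of $D$ on the left is at most $\frac12[\tilde X\otimes\Lambda_m:D]$ in absolute value. As in (i), we get $|\xi(g)-\xi(g')|\leq\sqrt m\,\eta(\tilde X)$, and the result follows.
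\end{proof}

Fix an absolute constant $z_0$ with $1-2^{-10}\leq z_0<1$ such that
\begin{equation}\label{EShort}
|\psi(g)|\leq z_0\psi(1)
\end{equation}
whenever $6\leq m\leq10$, $\psi$ is a non-linear irreducible Brauer character of $\SSS_m$, and $g\neq1$ is $p$-regular. Call a family {\em spaced} if its members are supported in pairwise disjoint sets of size $6$.

\begin{Lemma}\label{LLocal}
If $X$ is an $\F\SSS_m$-module and $\cP\subseteq\SSS_m$ is a spaced family, then $\eta(X)\leq Z_\cP(X,z_0)$.
\end{Lemma}

\begin{proof}
First let $m=6$, $|\cP|=1$, and let $X$ be irreducible. If $\dim X=1$, then $Z_\cP(X,z_0)=1\geq\eta(X)$. Otherwise $X$ is faithful, so every irreducible module is a composition factor of a tensor power of $X$. The set $\cH_6$ contains the trivial module. It does not contain all irreducible modules, because there is a $p$-core of size $6$ which is not a hook: $(3,2,1)$ for $p=2$, $(4,2)$ for $p=3$, and $(3,3)$ for $p\geq5$. So $X\otimes\Lambda_6$ has a composition factor outside $\cH_6$. As $\dim X\leq16$,
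$$\eta(X)\leq\dim X-2^{-6}\leq z_0\dim X\leq Z_\cP(X,z_0).$$

In general, let $k:=|\cP|$, and let $Y\cong\SSS_6^k$ be the Young subgroup on the $6$-sets. The restriction of $\Lambda_m$ to $Y$ is a sum of $2^{m-6k}$ copies of $\Lambda_6^{\boxtimes k}$. So each $D\in\cH_m$ has only $Y$-composition factors $D_1\boxtimes\dots\boxtimes D_k$ with all $D_i\in\cH_6$. Counting all factors of this form in $X\otimes\Lambda_m$, we get
$$\eta(X)\leq\sum\eta(X_1)\cdots\eta(X_k),$$
the sum being over the $Y$-composition factors $X_1\boxtimes\dots\boxtimes X_k$ of $X$, with multiplicities. Now apply the first paragraph to each $X_i$.
\end{proof}

\subsection{Values on arbitrary permutations}

\begin{Proposition}\label{PAll}
Let $n\geq29$, let $H=\SSS_n$ or $\AAA_n$, and let $1\neq g\in H$ be $p$-regular. There is a spaced family $\cP$ with $|\cP|\geq\supp(g)/16$ such that, for every $\F H$-module $X$ with Brauer character $\xi$,
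$$|\xi(g)|\leq\kappa\,Z_\cP(X,z_0).$$
Here $\kappa:=(2\sqrt n)^{\sqrt n}$ if $H=\AAA_n$ and the cycles of $g$, including fixed points, have distinct odd lengths, and $\kappa:=1$ otherwise.
\end{Proposition}

\begin{proof}
Put $s:=\supp(g)$.

{\sf Case 1:} $H=\SSS_n$. We choose disjoint $g$-invariant sets $\Omega_1,\dots,\Omega_b$, with $b\geq1$. If $s\leq5$, take one set of size $6$ containing the support. If $s\geq6$, take each cycle of length at least $6$, and group the cycles of lengths $2,\dots,5$ into sets of sizes $6,\dots,10$, leaving over at most $5$ points. Let $\Omega_0$ be the complement of all these sets. For $i\geq1$, choose a spaced family $\cP_i$ of size $\lfloor|\Omega_i|/6\rfloor\geq|\Omega_i|/11$ in $\SSS(\Omega_i)$, and let $\cP:=\bigcup_i\cP_i$. Then $s\leq11|\cP|+5\leq16|\cP|$.

Let $X_0\boxtimes\dots\boxtimes X_b$ be a composition factor of $X$ over $\prod_i\SSS(\Omega_i)$. Let $\xi_i$ be the Brauer character of $X_i$, and $g_i$ the restriction of $g$ to $\Omega_i$. We have $|\xi_0(g_0)|\leq\dim X_0$. For $i\geq1$ we have $|\xi_i(g_i)|\leq Z_{\cP_i}(X_i,z_0)$. This follows from Lemmas~\ref{LCycle}(i) and~\ref{LLocal} if $g_i$ is transitive on $\Omega_i$. Otherwise it follows from \eqref{EShort} if $\dim X_i>1$, and is trivial if $\dim X_i=1$. Multiply these bounds and sum over the composition factors.

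{\sf Case 2:} $H=\AAA_n$. An $r$-cycle generates a subgroup normalized by an $(r-1)$-cycle on the same points. So for any non-empty family $\cQ\subseteq\AAA_m$, some odd permutation normalizes every $\langle t\rangle$ with $t\in\cQ$. Hence, for any $\F\AAA_m$-module $X'$,
\begin{equation}\label{EDouble}
Z_\cQ(\ind^{\SSS_m}X',z)=2Z_\cQ(X',z).
\end{equation}
If the $\SSS_n$-class of $g$ does not split in $\AAA_n$, then $(\ind^{\SSS_n}\xi)(g)=2\xi(g)$, and Case 1 applies.

Otherwise the cycles of $g$ have distinct odd lengths. Let $\Omega_1,\dots,\Omega_b$ be those of length at least $7$. Then $b\leq\sqrt n$, and the complement $\Omega_0$ has size at most $9$. Define $\cP_i$ and $\cP$ as before, so that $|\cP|\geq(n-9)/11\geq n/16$. Argue as in Case 1 with the subgroup $\prod_i\AAA(\Omega_i)$. By Lemmas~\ref{LCycle}(ii) and~\ref{LLocal} and by \eqref{EDouble}, we now have $|\xi_i(g_i)|\leq2\sqrt n\,Z_{\cP_i}(X_i,z_0)$ for $i\geq1$, which gives the result.
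\end{proof}

\section{Small level and wreath products}\label{SWreath}

Throughout the section, $\la=(n-\ell,\mu)$, $d$ and $M$ are as in \S\ref{SSInd}, and $\varphi:=\varphi^\la$. We put $T:=\lceil\log_2(2n/\ell)\rceil$ and assume that $(T+10)\ell\leq n$.

By unitriangularity, $\varphi$ is an integral combination of the Brauer characters of the $M^\nu$ with $\nu_1\geq n-\ell$. In a $\nu$-tabloid fixed by $g$, the points outside the first row form a $g$-invariant set of size at most $\ell$. Separating the fixed points in this set from the other cycles, we obtain, for all $p$-regular $g$,
\begin{equation}\label{EPoly}
\varphi(g)=\sum_S\theta(g|_S,\fix(g)).
\end{equation}
Here $S$ runs over the unions of non-trivial cycles of $g$ with $0\leq|S|\leq\ell$, and $\theta(g|_S,\cdot)$ is a polynomial of degree at most $\ell-|S|$ which depends on $g|_S$ only through its cycle type. In particular, $\varphi(g)$ is determined by $m_1(g),\dots,m_\ell(g)$. We will bound the polynomials $\theta$.

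\begin{Lemma}\label{LOrbits}
If $b<2^T$, then a Sylow $r$-subgroup $P$ of $\SSS_b$ has at most $(8T)^i$ orbits on $i$-subsets.
\end{Lemma}

\begin{proof}
Using the base $r$ expansion of $b$, identify the points with the leaves of at most $4T$ complete $r$-ary trees of height less than $T$. The group $P$ is generated by the cyclic rotations of the branches at the internal vertices. List the points of a subset from left to right. For a point which is the first in its tree, record the tree. For any other point, record the depth of its last common ancestor with the preceding point, together with the difference between the positions of the two branches leading to them. There are at most $8T$ possibilities for each entry.

Subsets with the same record lie in the same orbit. Indeed, within one tree the entries of depth $0$ determine the occupied branches at the root up to a rotation, and the other entries give the records inside these branches. So we can use induction on the height.
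\end{proof}

\begin{Lemma}\label{LLong}
Let $y$ be a $p$-regular permutation of a set of $j\leq(T+1)\ell$ points. There is a $p$-regular permutation $x$ of the other $n-j$ points, with all cycles longer than $\ell$, such that $|\varphi(yx)|\leq d(88eT)^\ell$.
\end{Lemma}

\begin{proof}
Choose $L\in\{\ell+1,\ell+2\}$ prime to $p$, and write $n-j=Lb+m$ with $2L\leq m<3L$. On $m$ of the points, let $x_0$ have cycle type $(m)$ if $p\nmid m$, and $(m-L,L)$ otherwise. On the remaining $Lb$ points consider $P\wr\CCC_L$, with $P$ as in Lemma~\ref{LOrbits}. Let $Q:=P^L$ be the base group, let $x_1$ generate $\CCC_L$, and put $x:=x_0x_1$.

Every element of $x_1Q$ has all its cycle lengths divisible by $L$. So $\varphi$ is constant on the coset $yxQ$, which lies in the $p'$-group $\langle yx_0\rangle\times(P\wr\CCC_L)$. The average of $\varphi$ over this coset is the value at $yx$ of the Brauer character of $(D^\la)^Q$. By Lemma~\ref{LInd},
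$$|\varphi(yx)|\leq\dim(D^\la)^Q\leq\dim M^Q.$$
The right side is at most $d$ times the number of $Q$-orbits on $\ell$-sets. Since $j+m\leq11T\ell$ and $b\leq n/\ell<2^T$, this number is at most
$$\sum_{i=0}^\ell\binom{11T\ell}{\ell-i}\binom{L+i-1}i(8T)^i\leq2^{2\ell+1}(11T)^\ell\sum_{i=0}^\ell\frac{\ell^{\ell-i}}{(\ell-i)!}\leq(88eT)^\ell.\qedhere$$
\end{proof}

\begin{Proposition}\label{PTheta}
Put $C_1:=352e^2$. If $h$ is a fixed-point-free $p$-regular permutation of $j\leq\ell$ points and $f\geq0$, then
$$|\theta(h,f)|\leq d\,C_1^\ell\,T^j(T+f/\ell)^{\ell-j}.$$
\end{Proposition}

\begin{proof}
Let $a$ be an integer with $0\leq a\leq T\ell$, and let $S$ be a union of cycles of $h$. Apply Lemma~\ref{LLong} to $h|_S$ with $a$ fixed points adjoined. By \eqref{EPoly},
$$\Bigl|\sum_{S'\subseteq S}\theta(h|_{S'},a)\Bigr|\leq d(88eT)^\ell,$$
where $S'$ runs over unions of cycles. By inclusion and exclusion, $|\theta(h,a)|\leq d(176eT)^\ell$.

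Newton interpolation at the points $0,T,2T,\dots$ gives $\theta(h,f)=\sum_{k=0}^{\ell-j}\binom{f/T}k\Delta_k$, where the $k$th difference satisfies $|\Delta_k|\leq2^kd(176eT)^\ell$. The result follows, since
$$\sum_{k=0}^{\ell-j}\Bigl|\binom{f/T}k\Bigr|\leq\sum_{k=0}^{\ell-j}\Bigl(1+\frac f{T\ell}\Bigr)^k\frac{\ell^k}{k!}\leq e^\ell\Bigl(1+\frac f{T\ell}\Bigr)^{\ell-j}.\qedhere$$
\end{proof}

\section{Proofs of the main theorems}\label{SMain}

Put $f:=\fix(g)$, $s:=\supp(g)$ and
$$\omega:=\frac{f+\ell}{n+\ell}=1-\frac s{n+\ell}.$$

\subsection{Proof of Theorem B}
We may assume that $\la_1=n-\ell$. After enlarging $C$, we may also assume that $\ell/n$ is small enough for Section~\ref{SWreath} to apply, since otherwise the bound exceeds $1$. Put $\sigma:=f/\ell+2T(1+\tau)$. For $k\geq2$ we have $m_k(g)(T/\sigma)^k\leq2^{-k}\ell$. So \eqref{EPoly} and Proposition~\ref{PTheta} give
$$|\varphi^\la(g)|\leq d(C_1\sigma)^\ell\sum_S(T/\sigma)^{|S|}\leq d(C_1\sigma)^\ell\prod_{k\geq2}\bigl(1+(T/\sigma)^k\bigr)^{m_k(g)}\leq d(eC_1\sigma)^\ell.$$
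By Lemma~\ref{LInd}, $\varphi^\la(1)\geq d(2N/\ell)^\ell\geq d\,(n/(5\ell))^\ell$. The theorem follows, as $T\leq3\log(2n/\ell)$.

\subsection{Proof of Theorem A}
We may assume that $n\geq29$ and $g\neq1$. Let $\cP$ be as in Proposition~\ref{PAll}, and extend it to a full family $\cA$. Put $a:=(1-z_0)|\cP|/N\leq1$. For random $J\subseteq\cA$, Lemma~\ref{LSample}, Jensen's inequality and Theorem~\ref{TWeights} give
\begin{equation}\label{EZ}
\frac{Z_\cP(D^\la,z_0)}{\dim D^\la}\leq\Ex\,e^{-a|J|}\leq\bigl(\Ex\,e^{-|J|}\bigr)^a\leq e^{-c_2\ell s/n},
\end{equation}
where $c_2:=c_1(1-z_0)/16$. By Proposition~\ref{PAll},
\begin{equation}\label{EExp}
|\varphi^\la(g)|/\varphi^\la(1)\leq e^{-c_2\ell s/n}.
\end{equation}

Next, $\tau\leq\sqrt{n/\ell}$, and both $f/n$ and $\ell/n$ are at most $2\omega$. So Theorem B bounds the ratio by $(C_2\omega^{1/3})^\ell$, for an absolute constant $C_2>1$. If $\omega\leq\omega_0:=C_2^{-12}$, this is at most $\omega^{\ell/4}$. If $\omega\geq\omega_0$, then
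\begin{equation}\label{EOmega}
\log(1/\omega)\leq(1-\omega)/\omega\leq s/(\omega_0n),
\end{equation}
and \eqref{EExp} bounds the ratio by $\omega^{c_2\omega_0\ell}$. This proves the first inequality. The second follows from $\omega\leq e^{-s/(2n)}$ and $e^{-2\ell/n}\leq\max(1-\ell/n,1/2)$.

\begin{Remark}\label{RSharp}
Let $p$ be odd and prime to $n$, and let $\ell\leq n/5$ be a positive multiple of $r$. The module $S^{(n-\ell,1^\ell)}\cong\bigwedge^\ell S^{(n-1,1)}$ is irreducible. It has a non-zero weight space with $|J|=\ell$, so its level is $\ell$ by \eqref{ELevel} and \eqref{EVanish}. Let $g$ be a product of disjoint $r$-cycles with $f\geq1$. The character value at $g$ is the coefficient of $y^\ell$ in $(1+y)^{f-1}(1+y^r)^{s/r}$. So the ratio is at least $((f-\ell)/(n-\ell))^\ell$ if $f\geq2\ell$, and at least $(\ell/(en))^\ell$ if $f<2\ell$. In both cases it is at least $\omega^{C\ell}$ for an absolute constant $C$.
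\end{Remark}

\subsection{Proof of Theorem A$'$}
We may assume that $n$ is large and $g\neq1$. Let $\cP$ and $\kappa$ be as in Proposition~\ref{PAll}. If $\kappa>1$, then $s\geq n-1$ and $\kappa=e^{o(n)}$.

(i) By Theorem A, we may assume that $D^\la=\ind^{\SSS_n}X$ for the $\F\AAA_n$-module $X$ in question. Then $\ell\geq n/5$. For $p=2$ this holds because $\la_1\leq(n+2)/2$ by \cite[Theorem 1.1]{Be}. For odd $p$ we have $\la=\la^\Mull$. Consider a common eigenvector in $D^\la$ of $\lfloor n/2\rfloor$ disjoint transpositions. The argument for \eqref{EVanish} shows that at most $\ell$ of them have eigenvalue $-1$. Tensoring with $\sgn$ shows that at most $\ell$ have eigenvalue $1$. So $2\ell\geq\lfloor n/2\rfloor$.

By Proposition~\ref{PAll}, \eqref{EDouble} and \eqref{EZ}, the character ratio of $X$ at $g$ is at most $\kappa e^{-c_2\ell s/n}\leq e^{-c_2\ell s/(2n)}$. Since $\omega\geq1/6$, we conclude by \eqref{EOmega} with $1/6$ in place of $\omega_0$.

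(ii) Let $V$ afford $\psi$. Then $X:=V\otimes V^*$ is a module for $\SSS_n$ or $\AAA_n$, with character value $|\psi(\hat g)|^2$ at $g$. As $\cP=\{t_1,\dots,t_k\}$ is spaced, its members lie in natural subgroups $\AAA_5$ with disjoint supports. Their preimages are copies of $SL_2(5)$. These commute with each other, since they are perfect and commute modulo the center. Over their product, $X$ has a filtration with quotients $X_1\boxtimes\dots\boxtimes X_k$, where each $X_i$ is a tensor product of two faithful irreducible modules for $SL_2(5)$.

A lift of $t_i$ is non-scalar on each of the two tensor factors, so $t_i$ acts non-trivially on $X_i$. Moreover, $\dim X_i\leq36$. Hence
$$|\psi(\hat g)|^2\leq\kappa\,Z_\cP(X,z_0)\leq\kappa\Bigl(1-\frac{1-z_0}{36}\Bigr)^{s/16}\psi(1)^2,$$
and the result follows.

\subsection{Proof of Corollary C}
We may assume that $\ell\geq1$. The definition of $E(g)$ gives $m_k(g)\leq n^{kE(g)}$ for all $k$. So $f$ and $\tau$ are at most $n^{E(g)}$. By \cite[Theorems B, C]{KMT2}, as recorded in \cite[\S2.4]{KMT}, we have $\varphi^\la(1)\geq2^{\ell/2}$. Hence $\ell\leq3n^\eps$. For large $n$, Theorem B therefore bounds the ratio by $n^{(E(g)+2\eps-1)\ell}$. If $E(g)+2\eps\leq1$, we conclude using $\varphi^\la(1)\leq n^\ell$. Otherwise there is nothing to prove.

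\subsection{Proof of Corollary D}
Let $\Psi$ be the character of $P(D)$. The multiplicity equals $\frac1{n!}\sum_g\varphi^\la(g)^k\,\overline{\Psi(g)}$, the sum being over the $p$-regular elements. The term $g=1$ is the main term. We have $|\Psi(g)|\leq\Psi(1)$, and at most $n^s$ permutations move exactly $s$ points. So \eqref{EExp}, with $C:=2/c_2$, gives $|\vartheta|\leq\sum_{s\geq2}n^sn^{-2s}\leq1/n$.

\end{document}
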